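\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,bm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Majority dynamics on sparse pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \emph{majority dynamics}, all vertices of a graph repeatedly and simultaneously adopt the $\pm1$-opinion held by most of their neighbors. Chakraborti, Kim, Lee and Tran proved that uniformly random opinions on $G(n,p)$ become unanimous when $p\ge\lambda'n^{-3/5}\log n$, and Goel and Sah recently extended this to all polynomial average degrees.

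We show that the graph need not be random. On \emph{every} $d$-regular graph with $d\gg n^{1/k}$ and nontrivial eigenvalues $O(\sqrt d)$, with high probability almost all vertices hold the initial majority opinion after $k$ days, and all of them do after $2k$ days. The same is true on every spanning subgraph of minimum degree $(1-o(1))d$, so the theorem for $G(n,p)$ is locally resilient. If the minimum degree is only $\Omega(d)$, any initial bias $\omega(n^{-1/2})$ still forces unanimity. In this last statement the eigenvalue bound is optimal up to a factor $O(\sqrt{\log n})$.
\end{abstract}

\section{Introduction}\label{sec:intro}

\emph{Majority dynamics} describes a population whose members keep conforming to their acquaintances. Each vertex $v$ of a graph $G$ on $[n]$ starts with an \emph{opinion} $s_0(v)\in\{\pm1\}$, and its opinion on Day $t+1$ is
\[
s_{t+1}(v)=\begin{cases}\sgn H_t(v)&\text{if }H_t(v)\neq0,\\ s_t(v)&\text{if }H_t(v)=0,\end{cases}
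\qquad\text{where }H_t(v):=\sum_{u\sim v}s_t(u).
\]
We call $S_t:=\sum_v s_t(v)$ the \emph{lead} on Day $t$. The process always ends with period at most two~\cite{GO80}, and the basic question is whether it ends in agreement. For the Erd\H{o}s--R\'enyi random graph, Benjamini, Chan, O'Donnell, Tamuz and Tan predicted the following answer.

\begin{conjecture}[{\cite[Conjecture 1.5]{BCOTT16}}]\label{conj:main}
Let $\eps>0$, $p=\omega(1/n)$ and $G=G(n,p)$, and let $s_0$ be uniformly random. Then, with probability at least $1-\eps$, we have $|S_t|\ge(1-2\eps)n$ for all large $t$.
\end{conjecture}

Fountoulakis, Kang and Makai~\cite{FKM20} proved this for $p\ge\lambda n^{-1/2}$ with a large constant $\lambda$. Chakraborti, Kim, Lee and Tran~\cite{CKLT} went below that density, showing that the state $\sgn S_0$ is unanimous after six days if $\lambda'n^{-3/5}\log n\le p\le\lambda n^{-1/2}$. Jaffe~\cite{J25} and Kim and Tran~\cite{KT25} lowered the exponent to $-2/3$. Most recently, Goel and Sah~\cite{GS26} treated $p\ge n^{-1+\delta}$ for every fixed $\delta>0$, by exposing the degrees between classes of vertices with equal opinion histories and applying asymptotic enumeration of graphs.

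These proofs use the randomness of the edges while the lead is small, and pass to a deterministic expansion argument once it is large. The expansion argument is due to Mossel, Neeman and Tamuz~\cite{MNT14} and to Zehmakan~\cite{Z20}. On a $d$-regular graph whose nontrivial eigenvalues are $O(\sqrt d)$, it applies from a lead of order $n/\sqrt d$, whereas random opinions provide a lead of order only $\sqrt n$.

\medskip

Our main result is that expansion also suffices while the lead is small. Write $A_\Gamma$ for the adjacency matrix of a graph $\Gamma$ and $J$ for the all-ones matrix. We say that a graph $\Gamma$ on $[n]$ is a \emph{$(p,K)$-expander} if its maximum degree is at most $Knp$ and
\[
\|A_\Gamma-pJ\|\le K\sqrt{np}
\]
in the operator norm. For $K\geq1$, this includes every $d$-regular graph with nontrivial eigenvalues at most $K\sqrt d$ in absolute value, where $p=d/n$. Paley graphs and the non-bipartite Ramanujan graphs of~\cite{LPS88} are explicit examples.

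\begin{theorem}\label{thm:main}
For every integer $k\ge2$ and all $K,\eps>0$, there is $\gamma>0$ with the following property. Let $\Gamma$ be a $(p,K)$-expander with $(np)^k\ge n/\gamma$, and let $G$ be a spanning subgraph of $\Gamma$. Suppose that all degrees in $G$ and in $\Gamma$ lie between $(1-\gamma)np$ and $(1+\gamma)np$. If $s_0$ is uniformly random, then with probability at least $1-\eps$ majority dynamics on $G$ satisfies
\begin{enumerate}[(i)]
\item $s_k(v)=\sgn S_0$ for all but at most $\eps n$ vertices $v$, and
\item $s_{2k}(v)=\sgn S_0$ for every vertex $v$.
\end{enumerate}
\end{theorem}

The day in (i) is best possible: if $(np)^{k-1}\ll n$, then $S_{k-1}=o(n)$ with high probability, by \cref{lem:local}(i) below.

There is an absolute constant $K$ such that, for $np\gg\log n$, the graph $G(n,p)$ is with high probability a $(p,K)$-expander~\cite[Theorem~5.2]{LR15} with all degrees $(1+o(1))np$. Hence we obtain a local resilience theorem in the sense of Sudakov and Vu~\cite{SV08}.

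\begin{corollary}\label{cor:res}
For every $k\ge2$ and $\eps>0$, there is $\gamma>0$ such that the following holds with high probability whenever $p\gg n^{-1+1/k}$. On every spanning subgraph of $G(n,p)$ with minimum degree at least $(1-\gamma)np$, uniformly random opinions reach the unanimous state $\sgn S_0$ by Day $2k$ with probability at least $1-\eps$.
\end{corollary}

With no edges deleted, the case $k=3$ contains the main theorem of~\cite{CKLT}, including its six days, and general $k$ gives the theorem of Goel and Sah for random opinions. Letting $k$ grow slowly, we also reach some densities $p=n^{-1+o(1)}$. However, we do not settle \cref{conj:main} in full; see \cref{sec:conclude}.

If the initial opinions are slightly biased, then most of the edges may be deleted, and the degree may tend to infinity arbitrarily slowly. Let $\PP_\theta$ denote the law under which the opinions $s_0(v)$ are independent with mean $\theta$.

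\begin{theorem}\label{thm:bias}
Fix $k,K\ge1$ and let $np\to\infty$. Let $G$ be a spanning subgraph of a $(p,K)$-expander, with minimum degree at least $np/K$. If
\[
\theta\gg\max\{n^{-1/2},(np)^{-k/2}\},
\]
then, with high probability under $\PP_\theta$, all but $o(n)$ vertices hold $+1$ on Day $k$, and all vertices hold $+1$ after $O(\log n/\log np)$ further days.
\end{theorem}

By \cref{lem:cube}(ii), no smaller order of bias gives the conclusion on Day $k$. For regular expanders, \cite{MNT14,Z20} require a bias of order $(np)^{-1/2}$. The analogous fact that any inverse power of the degree suffices on regular trees was proved by Kanoria and Montanari~\cite{KM11}, using the cavity method.

\medskip

Our strategy is to avoid computing any distribution. We regard $s_t(v)$ as an increasing Boolean function of $s_0$ and follow its \emph{total influence} $I(s_t(v))$, the expected number of initial opinions whose reversal would change it. This function has $O((np)^t)$ relevant variables, so its total influence is $O((np)^{t/2})$. The key lemma says that this bound is attained.

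\begin{lemma}\label{lem:key}
Let $G$ be as in \cref{thm:bias}, and let $t\ge0$ be fixed with $(np)^t=O(n)$. For every $\alpha>0$, there is $c>0$ such that, for large $n$, all but at most $\alpha n$ vertices $v$ satisfy $I(s_t(v))\ge c(np)^{t/2}$.
\end{lemma}

The proof is a short induction. If the lemma holds on Day $t$, then a bias $M(np)^{-(t+1)/2}$ with $M$ a large constant produces a lead on Day $t$ at which expansion takes over, so $s_{t+1}(v)$ is very likely to be $+1$. But this bias changes the law of the $O((np)^{t+1})$ variables relevant to $s_{t+1}(v)$ by an essentially bounded factor. Hence $s_{t+1}(v)$ must have large total influence even without any bias.

\cref{sec:prelim} collects the tools, and \cref{sec:first} proves \cref{lem:key}. In \cref{sec:lead}, we show that the amplified lead has the sign of $S_0$. Both theorems are deduced in \cref{sec:after}.

\section{Preliminaries}\label{sec:prelim}

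We work with sequences of graphs, and $n$ is always taken sufficiently large. We write $f\gg g$ if $g/f\to0$, and \emph{w.h.p.} means with probability $1-o(1)$. Until the end of \cref{sec:after}, $d:=np\to\infty$, $K\ge2$ is fixed, $\Gamma$ is a $(p,K)$-expander, and $G$ is a spanning subgraph of $\Gamma$ with minimum degree at least $d/K$. Put $A:=A_G$. Implicit constants may depend on $K$, on the number of days considered, and on the constant in any standing assumption $d^t=O(n)$. The norm $\|\cdot\|$ of a vector is Euclidean, and $\PP:=\PP_0$.

Let $B_t(v)$ be the ball of radius $t$ around $v$ in $G$, and let $N_t:=\max_v|B_t(v)|=O(d^t)$. We often write $x$ for $s_0$. Since $s_{t+1}(v)=\sgn(H_t(v)+s_t(v)/2)$, each $s_t(v)$ is an increasing, odd function of $x$ that depends only on the coordinates in $B_t(v)$.

The first lemma is a one-sided expander mixing lemma, which survives the deletion of edges.

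\begin{lemma}\label{lem:mix}
Let $F$ be a spanning subgraph of $\Gamma$ with maximum degree $\Delta$, and let $a,b\in\mathbb R^n$. Then
\begin{enumerate}[(i)]
\item $|a^{T}A_Fb|\le p\|a\|_1\|b\|_1+K\sqrt d\,\|a\|\|b\|$;
\item if $b$ has at most $N$ nonzero entries, then $\|A_Fb\|^2\le(K^2d+2p\Delta N)\|b\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take absolute values entrywise and use $|a^TA_Fb|\le|a|^TA_\Gamma|b|$. For (ii), apply (i) with $a=A_Fb$. As $\|a\|_1\le\Delta\|b\|_1$ and $\|b\|_1^2\le N\|b\|^2$, we get
$\|a\|^2\le p\Delta N\|b\|^2+\frac12\|a\|^2+\frac12K^2d\|b\|^2$.
\end{proof}

Suppose that the vertices $w$ carry independent random variables $\omega_w$. A bounded random vector $f\in\mathbb R^n$ is \emph{$t$-local} if each $f(u)$ is a function of $(\omega_w)_{w\in B_t(u)}$.

\begin{lemma}\label{lem:local}
Let $f$ be $t$-local, and let $F$ and $\Delta$ be as above. Then
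\begin{enumerate}[(i)]
\item $\Var\sum_uf(u)\le N_t\sum_u\Var f(u)$;
\item $\sum_v\Var\,(A_Ff)(v)\le(K^2d+2p\Delta N_t)\sum_u\Var f(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Reveal $\omega_1,\dots,\omega_n$ in order, and let $f_w:=\EE[f\mid\omega_1,\dots,\omega_w]-\EE[f\mid\omega_1,\dots,\omega_{w-1}]$. Martingale differences are orthogonal, so $\EE\|Q(f-\EE f)\|^2=\sum_w\EE\|Qf_w\|^2$ for every matrix $Q$. The vector $f_w$ is supported on $B_t(w)$. Now take $Q=\one^T$ and use the Cauchy--Schwarz inequality, or take $Q=A_F$ and use \cref{lem:mix}(ii).
\end{proof}

We turn to Boolean functions; see~\cite{OD14} for background. A coordinate $w$ is \emph{pivotal} for $f:\{\pm1\}^n\to\{\pm1\}$ at $x$ if reversing $x_w$ changes $f(x)$, and $I(f):=\sum_w\PP[w\text{ is pivotal}]$. For increasing $f$, this is the sum of the degree-one Fourier coefficients.

\begin{lemma}\label{lem:cube}
Let the increasing function $f:\{\pm1\}^n\to\{\pm1\}$ and the event $E$ each depend on at most $N$ coordinates, and let $\theta\geq 0$ with $\theta^2N\le1$. Then
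\begin{enumerate}[(i)]
\item $I(f)\le\sqrt N$ and $|\EE_\theta f-\EE f-\theta I(f)|\le\theta^2N$;
\item $|\PP_\theta[E]-\PP[E]|\le\theta\sqrt N$ and $\PP_\theta[E]\le2\sqrt{\PP[E]}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\EE_\theta f=\sum_S\hat f(S)\theta^{|S|}$ and $\sum_S\hat f(S)^2=1$. Both parts of (i) follow from the Cauchy--Schwarz inequality, since $\sum_{j\ge2}\binom Nj\theta^{2j}\le(\theta^2N)^2$. On the relevant coordinates, the density of $\PP_\theta$ with respect to $\PP$ has second moment at most $(1+\theta^2)^N\le1+2\theta^2N$, which gives (ii).
\end{proof}

Call an edge of the cube \emph{$R$-central} if both of its ends satisfy $|\sum_wx_w|\le R$. Let $I_R(f)$ be $2^{-(n-1)}$ times the number of $R$-central edges on which $f$ is not constant. In particular, $I_n(f)=I(f)$. The next lemma combines the Margulis--Russo formula with a change of measure.

\begin{lemma}\label{lem:russo}
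Let $f:\{\pm1\}^n\to\{\pm1\}$ be increasing and let $x$ be uniform. Let $W\subseteq[n]$ be a random set such that, given $W$ and the coordinates of $x$ outside $W$, the coordinates in $W$ are still uniform. Obtain $x'$ from $x$ by resetting each coordinate in $W$ to $+1$ independently with probability $\theta$. Then, for all $R,R'\ge0$,
\[
\PP\Big[f(x)\ne f(x'),\ \ \sum_{w\in W}x'_w\le R',\ \ -R\le\sum_wx_w\le\sum_wx'_w\le R\Big]\le\frac\theta2\,e^{\theta R'}I_R(f).
\]
\end{lemma}
\begin{proof}
Condition on $W$ and the coordinates outside $W$. Take independent uniform $\omega_w\in[0,1]$ for $w\in W$, and for $0\le\eta\le\theta$ set $x^\eta_w=+1$ exactly when $\omega_w\le(1+\eta)/2$. This gives an increasing path in the cube from $x=x^0$ to $x'=x^\theta$. On the event in question, the path crosses an $R$-central edge on which $f$ changes, in some direction $w\in W$, at a time when $\sum_{u\in W\setminus\{w\}}x^\eta_u\le R'$.

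The time at which $w$ changes has density $1/2$ on $[0,\theta]$ and is independent of the other coordinates. At time $\eta$, these other coordinates have density $\prod_{u\in W\setminus\{w\}}(1+\eta x_u)$ with respect to the uniform measure. This is at most $e^{\theta R'}$ when their sum is at most $R'$. Hence the expected number of such crossings in direction $w$ is at most $\frac\theta2e^{\theta R'}$ times the conditional probability that the edge at $x$ in direction $w$ is counted by $I_R(f)$. Sum over $w$ and remove the conditioning.
\end{proof}

Finally, we need two facts about the layers of the cube. Write $x^{ww'}$ for $x$ with the coordinates $w$ and $w'$ exchanged.

\begin{lemma}\label{lem:slice}
Let $x$ be uniform on the nonempty layer $\{\sum_wx_w=j\}$.
\begin{enumerate}[(i)]
\item Every real function $g$ satisfies $\Var g(x)\le\frac1n\sum_{w,w'}\EE\big(g(x^{ww'})-g(x)\big)^2$.
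\item If $f:\{\pm1\}^n\to\{\pm1\}$ is increasing and odd, and $j\ge R\ge 0$, then $\EE f(x)\ge I_R(f)/(2\sqrt n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the theorem of Diaconis and Shahshahani~\cite{DS81} that the random transposition walk has spectral gap $2/n$. For (ii), the averages of $f$ over two consecutive layers differ by twice the proportion of edges between them on which $f$ changes. There are at most $n\binom n{\lfloor n/2\rfloor}\le\sqrt n\,2^n$ edges between any two layers. Summing from layer $-j$ to layer $j$ and using oddness gives $2\EE f(x)\ge I_R(f)/\sqrt n$.
\end{proof}

\section{Influences on the first days}\label{sec:first}

We first record what \cref{lem:key} on one day implies for the next day. Put
\[
\theta_t:=\max\{d^{-(t+1)/2},n^{-1/2}\}.
\]

\begin{lemma}\label{lem:push}
Suppose that $d^t\ll n$ and that the conclusion of \cref{lem:key} holds for $t$. For every $\alpha>0$, there are $c,M>0$ such that
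\begin{enumerate}[(i)]
\item $\sum_{u\sim v}I(s_t(u))\ge cd^{t/2+1}$ for all but at most $\alpha n$ vertices $v$;
\item $\frac1n\sum_v\PP_\theta\big[H_t(v)\le\sqrt d\,\big]\le2\alpha$ whenever $\theta\ge M\theta_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Choose $c'>0$ so that at most $\alpha n/(2K^2)$ vertices $u$ have $I(s_t(u))<c'd^{t/2}$. Their degrees sum to at most $\alpha nd/(2K)$, so at most $\alpha n$ vertices have $d/(2K)$ or more neighbors among them. Every other vertex satisfies (i) with $c=c'/(2K)$.

(ii) By monotonicity, we may take $\theta=M\theta_t$. Then $\theta d^{t/2}\to0$. Let
\[
\tau:=\theta_td^{t/2+1}=\max\big\{\sqrt d,\sqrt{d^{t+2}/n}\big\}.
\]
For $v$ as in (i), \cref{lem:cube}(i) and $\EE s_t(u)=0$ give
\[
\EE_\theta H_t(v)\ge c\theta d^{t/2+1}-O(\theta^2d^{t+1})=(1-o(1))cM\tau.
\]
By \cref{lem:local}(ii), the average over all $v$ of $\Var_\theta H_t(v)$ is $O(\tau^2)$, with a constant independent of $M$. As $\tau\ge\sqrt d$, Chebyshev's inequality proves (ii) when $M$ is large.
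\end{proof}

\begin{proof}[Proof of \cref{lem:key}]
We use induction on $t$, starting from $I(s_0(v))=1$. Suppose that the lemma holds for $t$ and that $d^{t+1}=O(n)$. Then $d^t\ll n$ and $\theta_t=O(d^{-(t+1)/2})$. By \cref{lem:push}(ii) and Markov's inequality, there is a constant $M$ such that, with $\theta:=Md^{-(t+1)/2}$, all but at most $\alpha n$ vertices $v$ satisfy
\[
\PP_\theta[s_{t+1}(v)=+1]\ge3/4.
\]
Fix such a vertex. Apply \cref{lem:russo} with $f=s_{t+1}(v)$, $W=B_{t+1}(v)$, $R=n$ and $R'=\theta|W|+3\sqrt{|W|}$. Since $f$ is odd, $\PP[f(x)\ne f(x')]\ge3/4-1/2$. By Chebyshev's inequality, $\PP[\sum_{w\in W}x'_w>R']\le1/9$. Therefore
\[
\frac14-\frac19\le\frac\theta2\,e^{\theta R'}I(f).
\]
As $|W|=O(d^{t+1})$, we have $\theta R'=O(1)$, and so $I(f)=\Omega(d^{(t+1)/2})$.
\end{proof}

\section{The sign of the lead}\label{sec:lead}

Throughout this section, all degrees in $G$ and $\Gamma$ are $(1+o(1))d$, and $\ell\ge1$ is a fixed integer with $d^\ell=O(n)$. The graph of deleted edges has maximum degree $o(d)$, so
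\begin{equation}\label{eq:gap}
\|A-pJ\|=o(d).
\end{equation}
The natural scale of $S_\ell$ is $\sigma:=\sqrt{nd^\ell}$. Let $\mu(j):=\EE[S_\ell\mid S_0=j]$, which is an odd function of $j$. We show that $S_\ell$ is close to $\mu(S_0)$, and then that $\mu(S_0)$ is large and has the sign of $S_0$.

We begin by showing that near-ties are rare.

\begin{lemma}\label{lem:anti}
For $0\le t<\ell$, we have $\displaystyle\lim_{\eta\to0}\limsup_{n\to\infty}\frac1n\sum_v\PP\big[|H_t(v)|\le\eta\sqrt d\,\big]=0$.
\end{lemma}
\begin{proof}
Fix $\alpha>0$, take $c$ from \cref{lem:push}(i), and call the vertices satisfying that bound \emph{good}. Fix a positive integer $m$ and put $\theta:=m^{-2}d^{-(t+1)/2}$ and $\eta:=cm^{-2}/4$. Using one uniform variable per vertex, couple $x^0\le x^1\le\dots\le x^m$ so that $x^j$ has law $\PP_{j\theta}$. Let $f_j(u)\in\{0,2\}$ be the increase of $s_t(u)$ from $x^{j-1}$ to $x^j$. The vector $f_j$ is $t$-local, and \cref{lem:cube}(i) gives
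\[
\EE f_j(u)=\theta I(s_t(u))+O(1/d)=O(d^{-1/2}).
\]
Thus $\Var f_j(u)=O(d^{-1/2})$. The corresponding increase of $H_t(v)$ is $(Af_j)(v)$. Its mean is at least $4\eta\sqrt d-O(1)$ for good $v$. Since $d^{t+1}=O(n)$, \cref{lem:local}(ii) shows that its variance is $O(\sqrt d)$ on average over $v$.

Consequently, for all but $o(n)$ good vertices $v$, w.h.p.\ all $m$ increases exceed $2\eta\sqrt d$. In that case, at most one of $x^1,\dots,x^m$ lies in $E_v:=\{|H_t(v)|\le\eta\sqrt d\}$. Hence $\PP_{j\theta}[E_v]\le1/m+o(1)$ for some $j\le m$. By \cref{lem:cube}(ii), for large $m$,
\[
\PP[E_v]\le\PP_{j\theta}[E_v]+m\theta\sqrt{N_{t+1}}=O(1/m)+o(1),
\]
with a constant independent of $m$ and $\alpha$. The average in the lemma is therefore at most $\alpha+O(1/m)+o(1)$, and $\alpha$ and $m$ were arbitrary.
\end{proof}

This lets us replace the sign function by a smooth one, a common device in the analysis of message passing algorithms. For the smooth process, the chain rule shows that all initial opinions matter almost equally.

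\begin{lemma}\label{lem:conc}
$\EE\big(S_\ell-\mu(S_0)\big)^2=o(\sigma^2)$.
\end{lemma}
\begin{proof}
Let $\bar A:=A/\sqrt d$. Given constants $\eta_0,\dots,\eta_{\ell-1}>0$, put $\phi_t(h):=\tanh(h/\eta_t)$ and define
\[
y_0:=x,\qquad y_{t+1}:=\phi_t(\bar Ay_t),\qquad L:=\sum_vy_\ell(v),
\]
where $\phi_t$ acts entrywise. Each $y_t$ is $t$-local and odd in $x$.

We first claim that, for every $t\le\ell$ and $\eps>0$, the constants $\eta_0,\dots,\eta_{t-1}$ can be chosen so that $\EE\|s_t-y_t\|^2\le\eps n$. This is trivial for $t=0$. For $t<\ell$, \cref{lem:anti} lets us choose $\eta_t$ with $\EE\|s_{t+1}-\phi_t(\bar As_t)\|^2\le\eps n/4$. Since $s_t-y_t$ has mean zero and $d^{t+1}=O(n)$, \cref{lem:local}(ii) gives
\[
\EE\|\phi_t(\bar As_t)-y_{t+1}\|^2\le\eta_t^{-2}\,\EE\|\bar A(s_t-y_t)\|^2=O(\eta_t^{-2})\,\EE\|s_t-y_t\|^2.
\]
By induction, the earlier constants can be chosen to make this at most $\eps n/4$, and the claim follows.

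Fix such constants for $t=\ell$. By \cref{lem:local}(i), $\EE(S_\ell-L)^2=O(\eps\sigma^2)$, with a constant independent of $\eps$. As $\mu(S_0)$ is the best mean-square approximation of $S_\ell$ by a function of $S_0$, it suffices to prove that
\begin{equation}\label{eq:L}
\Var(L\mid S_0)=o(\sigma^2)\quad\text{uniformly in the value of }S_0.
\end{equation}
From now on, implicit constants may depend on the $\eta_t$.

Regard $L$ as a smooth function on $\mathbb R^n$, and let $Q_t$ be the diagonal matrix with entries $\phi_t'(\bar Ay_t)$. Then
\[
\nabla L=\bar AQ_0\bar AQ_1\cdots\bar AQ_{\ell-1}\one=\bar Ab,\qquad\text{where }\|b\|_\infty=O(d^{(\ell-1)/2}).
\]
The vector $Jb$ is constant. So, by~\eqref{eq:gap}, $\nabla L$ is within distance $o(\sqrt d)\|b\|=o(\sigma)$ of a constant vector. Therefore, uniformly in $x$,
\begin{equation}\label{eq:grad}
\sum_{w,w'}(\partial_wL-\partial_{w'}L)^2=o(n\sigma^2).
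\end{equation}

Next, fix $x\in\{\pm1\}^n$ and $w,w'$, and let dots denote derivatives along the segment from $x$ to $x^{ww'}$. We have $\|\dot y_0\|=O(1)$, $\ddot y_0=0$ and, with products and squares of vectors taken entrywise,
\[
\dot y_{t+1}=Q_t\bar A\dot y_t,\qquad\ddot y_{t+1}=Q_t\bar A\ddot y_t+\phi_t''(\bar Ay_t)(\bar A\dot y_t)^2.
\]
The vector $\dot y_t$ is supported on $B_t(w)\cup B_t(w')$. Thus \cref{lem:mix}(ii) and induction give $\|\bar A\dot y_t\|=O(1)$ for $t<\ell$. It follows that $\|\ddot y_{t+1}\|_1\le O(\sqrt d)\|\ddot y_t\|_1+O(1)$, and so $|\ddot L|=O(d^{(\ell-1)/2})$. By Taylor's theorem,
\[
|L(x^{ww'})-L(x)|\le2|\partial_wL(x)-\partial_{w'}L(x)|+O(d^{(\ell-1)/2}).
\]
Together with~\eqref{eq:grad} and \cref{lem:slice}(i), this gives $\Var(L\mid S_0)=o(\sigma^2)+O(nd^{\ell-1})$, which is~\eqref{eq:L}.
\end{proof}

It remains to rule out that $\mu$ is flat near zero. For this we need the influence of $s_\ell(v)$ to be visible near the middle layer. The difficult case is $d^\ell=\Theta(n)$, where the bias used in \cref{sec:first} moves $S_0$ far from zero. We therefore reveal most of the opinions first and bias only the remaining ones that are close to a near-tie.

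\begin{lemma}\label{lem:slope}
For every $z>0$, there is $c>0$ such that $\mu(j)\ge c\sigma$ for all possible values $j\ge z\sqrt n$ of $S_0$.
\end{lemma}
\begin{proof}
Put $R:=z\sqrt n$. By \cref{lem:slice}(ii), it is enough to show that $I_R(s_\ell(v))=\Omega(d^{\ell/2})$ for at least half of the vertices $v$.

If $\ell=1$, then $s_1(v)$ is the majority of an odd number $(1+o(1))d$ of coordinates, namely those of the neighbors of $v$, together with $x_v$ if $\deg(v)$ is even. Each of these is pivotal when the others sum to zero, which has probability $\Omega(d^{-1/2})$. Independently, the remaining coordinates have sum at most $R-1$ in absolute value with probability $\Omega(1)$. Hence $I_R(s_1(v))=\Omega(\sqrt d)$.

Now let $\ell\ge2$. Choose a constant $\beta>0$ with $\PP[|S_0|\le R/2]\ge2\beta$. By oddness, every $v$ satisfies
\begin{equation}\label{eq:beta}
\PP\big[s_\ell(v)=-1,\ |S_0|\le R/2\big]\ge\beta.
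\end{equation}
By \cref{lem:push}(ii), there is a constant $M\ge1$ such that, with $\theta:=Md^{-\ell/2}$, at least half of the vertices $v$ satisfy
\begin{equation}\label{eq:pushed}
\PP_\theta\big[H_{\ell-1}(v)\le\sqrt d\,\big]\le\beta/4.
\end{equation}
Fix such a vertex $v$ and a small constant $\eta>0$. Below, $C$ denotes constants that may depend on $M$ and $z$ but not on $\eta$.

Let $U$ contain each vertex independently with probability $\eta^3$, independently of $x$. Call a vertex $y$ \emph{open} if the sum of $x_w$ over the neighbors $w\notin U$ of $y$ is at most $\eta\sqrt d$ in absolute value. Define
\[
W:=\{w\in U:\ w\in B_1(y)\text{ for some open }y\in B_{\ell-1}(v)\}.
\]
This set is determined by $U$ and the coordinates outside $U$, so it is admissible in \cref{lem:russo}. Given $w\in U$, any fixed vertex is open with probability at most $C\eta$, by the central limit theorem. Hence
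\begin{equation}\label{eq:W}
\EE|W|\le C\eta^4d^\ell.
\end{equation}
Mark each vertex independently with probability $\theta':=\theta/\eta^3$. Obtain $x^U$ and $x^W$ from $x$ by resetting to $+1$ the marked vertices in $U$ and in $W$, respectively. Then $x\le x^W\le x^U$, and $x^U$ has law $\PP_\theta$.

We show that $x^W$ has almost the same effect as $x^U$. Let $u\sim v$ and $f:=s_{\ell-1}(u)$. As $\theta'^2N_{\ell-1}=O(1/d)$, \cref{lem:cube}(i) gives
\begin{align*}
\EE[f(x^U)-f(x)]&=\theta I(f)+O(1/d),\\
\EE[f(x^W)-f(x)]&=\theta'\sum_w\PP[w\in W,\ w\text{ is pivotal for }f\text{ at }x]+O(1/d).
\end{align*}
For the second line, we condition on $W$ and the coordinates outside it. Suppose that $w$ is pivotal for $f$ at $x$. Since $f$ is a function of the Day 1 opinions on $B_{\ell-1}(v)$, reversing $x_w$ changes $s_1(y)$ for some $y\in B_{\ell-1}(v)$. This forces $w\in B_1(y)$ and $|H_0(y)|\le2$. Given $x$ and $w\in U$, the sum that decides whether $y$ is open has mean $O(1)$ and variance at most $2\eta^3d$. So $y$ is open with probability at least $1-3\eta$, and $\PP[w\in W\mid x]\ge\eta^3(1-3\eta)$. It follows that
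\[
\EE[f(x^U)-f(x^W)]\le3\eta\theta I(f)+O(1/d)\le C\eta/\sqrt d.
\]
Summing over $u\sim v$, we see that the nonnegative difference between the values of $H_{\ell-1}(v)$ at $x^U$ and at $x^W$ has mean at most $C\eta\sqrt d$. By Markov's inequality and~\eqref{eq:pushed},
\begin{equation}\label{eq:plus}
\PP\big[s_\ell(v)=-1\text{ when }s_0=x^W\big]\le\beta/4+C\eta.
\end{equation}

On the other hand, \eqref{eq:W} gives
\[
\EE\sum_w(x^W_w-x_w)=\theta'\,\EE|W|\le C\eta d^{\ell/2}\qquad\text{and}\qquad\EE\Big(\sum_{w\in W}x_w\Big)^2\le C\eta^4d^\ell.
\]
Recall that $d^{\ell/2}=O(\sqrt n)$, and put $R':=d^{\ell/2}$. With probability at least $1-C\eta$, we then have both
\[
\sum_w(x^W_w-x_w)\le R/2\qquad\text{and}\qquad\sum_{w\in W}x^W_w\le R'.
\]
Combine this with~\eqref{eq:beta} and~\eqref{eq:plus}, and fix $\eta$ small enough. The event in \cref{lem:russo}, for the function $s_\ell(v)$ and $x'=x^W$, now has probability at least $\beta/2$. As $\theta'R'=M/\eta^3$ is a constant, $I_R(s_\ell(v))=\Omega(1/\theta')=\Omega(d^{\ell/2})$.
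\end{proof}

\section{After Day $k$}\label{sec:after}

The last ingredient is the contraction argument of~\cite{MNT14,Z20}, which is also used in~\cite{CKLT}. We include its proof because we only have an upper bound on edge densities.

\begin{lemma}\label{lem:contract}
Fix an opinion, and let $D_t$ be the set of vertices that do not hold it on Day $t$. If $|D_t|\le n/(4K)$, then $|D_{t+1}|\le16K^4|D_t|/d$.
\end{lemma}
\begin{proof}
Each vertex of $D_{t+1}$ has at least $d/(2K)$ neighbors in $D_t$. By \cref{lem:mix}(i),
\[
\frac d{2K}|D_{t+1}|\le p|D_t||D_{t+1}|+K\sqrt{d|D_t||D_{t+1}|}.
\]
The first term on the right is at most half of the left-hand side. Rearranging gives the claim.
\end{proof}

\begin{proof}[Proof of \cref{thm:bias}]
By passing to subsequences, we may assume that each ratio $d^j/n$ with $j\le k$ converges in $[0,\infty]$. Let $t\le k-1$ be the largest integer with $d^t\ll n$. Either $t=k-1$ or $d^{t+1}=\Omega(n)$, and in both cases $\theta\gg\theta_t$. By \cref{lem:key} and \cref{lem:push}(ii), the expected number of vertices holding $-1$ on Day $t+1\le k$ is $o(n)$. Markov's inequality and repeated use of \cref{lem:contract} finish the proof.
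\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
If the theorem fails, there is a sequence of counterexamples with $\gamma\to0$. Along it, $n\to\infty$, $d^k\gg n$, and all degrees are $(1+o(1))d$. Passing to a subsequence, we find $1\le\ell\le k-1$ with $d^\ell=O(n)$ and $d^{\ell+1}\gg n$.

Choose $z>0$ so that $\PP[|S_0|<z\sqrt n]\le\eps/2$. By \cref{lem:conc,lem:slope}, there is $c>0$ such that
\begin{equation}\label{eq:lead}
S_\ell\sgn S_0\ge c\sigma
\end{equation}
with probability at least $1-\eps/2-o(1)$. Let $F$ be the graph of edges in $\Gamma$ but not in $G$. Its maximum degree is $o(d)$, and
\[
H_\ell-pS_\ell\one=(A_\Gamma-pJ)s_\ell-A_Fs_\ell.
\]
The first term has squared norm at most $K^2dn$. To the second we apply \cref{lem:local}(ii), recalling that $\EE s_\ell=0$. Since $p^2\sigma^2=d^{\ell+2}/n\gg d$, we obtain
\[
\EE\|H_\ell-pS_\ell\one\|^2=O(dn)+o(d^{\ell+2})=o(np^2\sigma^2).
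\]
Hence w.h.p.\ only $o(n)$ vertices have $|H_\ell(v)-pS_\ell|\ge cp\sigma$. When~\eqref{eq:lead} holds, all the other vertices adopt $\sgn S_0$ on Day $\ell+1\le k$. By \cref{lem:contract}, the number of vertices not holding $\sgn S_0$ is $o(n)$ on Day $k$, and it is $o(n/d^k)<1$ on Day $2k$. Thus (i) and (ii) hold with probability at least $1-\eps$ for large $n$, a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

\textbf{Why $\bm{O(\sqrt{np})}$?}
The expansion argument of~\cite{MNT14,Z20} only needs the eigenvalues to be a small multiple of the degree. In contrast, \cref{thm:bias} becomes false if its spectral hypothesis is relaxed by a factor of order $\sqrt{\log n}$. The following example satisfies all its other hypotheses with $k=5$ and $K=3$.

\begin{proposition}\label{prop:sharp}
For infinitely many $n$ and $d=np=n^{1/20}$, there is a graph $\Gamma$ with maximum degree at most $2d$ and $\|A_\Gamma-pJ\|=O(\sqrt{d\log n})$ that has a spanning subgraph $G$ with the following properties. The minimum degree of $G$ is at least $d/3$ and, w.h.p.\ under $\PP_\theta$ with $\theta=d^{-2}$, at least $n/5$ vertices hold $-1$ on every odd day.
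\end{proposition}
\begin{proof}
Let $m:=\lceil C\log N\rceil$ for a large constant $C$, and let $n:=2mN$. Take disjoint sets $X$ and $Y$ of sizes $N$ and $mN$, and a binomial random graph $F$ on $X\cup Y$ with edge probability $p$. Obtain $\Gamma$ by replacing each vertex of $X$ with $m$ twins. W.h.p.\ all degrees in $\Gamma$ are $(1+o(1))d$. By the spectral bound for random graphs quoted in the introduction, the three blocks of $A_\Gamma-pJ$ have norms $m\cdot O(\sqrt{d/m})$, $\sqrt m\cdot O(\sqrt d)$ and $O(\sqrt d)$. Hence $\|A_\Gamma-pJ\|=O(\sqrt{md})$.

We thin out the bipartite graph $F[X,Y]$ in three steps. First, delete an edge from each cycle of length at most six. W.h.p.\ these cycles are vertex-disjoint, because $d^{12}\ll n$. Second, let each vertex of $Y$ with even degree delete a random incident edge. Third, let each vertex of $X$ with even degree do the same. By the Chernoff bound, w.h.p.\ every vertex loses $O(m)$ edges, and each vertex of $X$ has only $O(d/m)$ neighbors affected by the third step. We obtain a bipartite graph $F'$ of girth at least eight such that
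\begin{itemize}
\item the degrees in $X$ are odd and equal to $(1+o(1))d/2$;
\item the degrees in $Y$ are $(1+o(1))d/(2m)$;
\item at least half of the neighbors of each vertex of $X$ have odd degree.
\end{itemize}
Let $G\subseteq\Gamma$ be the blow-up of $F'$. All its degrees are $(1+o(1))d/2$. Below, adjacency refers to $F'$.

On Day 1, all twins of $u\in X$ hold $a_u:=\sgn\sum_{y\sim u}x_y$. For $y\sim u$, let $T_{uy}$ be the sum of $a_{u'}$ over the neighbors $u'\ne u$ of $y$. However ties are resolved, $a_us_2(y)\ge a_u\sgn T_{uy}+\one_{\{T_{uy}=0\}}$, where $\sgn0=0$. So if
\begin{equation}\label{eq:stable}
\#\{y\sim u:T_{uy}=0\}>\Big|\sum_{y\sim u}\sgn T_{uy}\Big|\qquad\text{for all }u\in X,
\end{equation}
then the twins of each $u$ hold $a_u$ on Day 3 and, by the same argument, on every odd day.

Fix $u$ and work first under $\PP_0$. The variables $T_{uy}$, $y\sim u$, are symmetric, and they are independent because of the girth. By Hoeffding's inequality, the right-hand side of~\eqref{eq:stable} is at most $5\sqrt{d\log n}$ with probability $1-O(n^{-10})$. Suppose that $y$ has odd degree and condition on $x_y$. Then $T_{uy}$ is a sum of an even number $(1+o(1))d/(2m)$ of independent signs, each of mean $O(d^{-1/2})$. By the local limit theorem, $\PP[T_{uy}=0]=\Omega(\sqrt{m/d})$. By the Chernoff bound, the left-hand side of~\eqref{eq:stable} is $\Omega(\sqrt{md})$ with probability $1-O(n^{-10})$. For large $C$, the inequality at $u$ therefore fails with probability $O(n^{-10})$.

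This event depends on at most $d^3$ coordinates. By \cref{lem:cube}(ii) and a union bound, \eqref{eq:stable} holds w.h.p.\ under $\PP_\theta$ as well. Finally, $\EE_\theta a_u=o(1)$ and $\Var_\theta\sum_ua_u\le Nd^2$, so w.h.p.\ $(1/4+o(1))n$ twins hold $-1$ on all odd days.
\end{proof}

The graph $G$ in this example is bipartite, so it does not determine how far the spectral hypothesis can be relaxed in \cref{thm:main}. We also have not determined the best value of $\gamma$ in \cref{cor:res}.

\medskip

\noindent\textbf{Smaller degrees.}
Each step in the proof of \cref{lem:key} pays the factor $e^{\theta R'}$, which is exponential in $M^2$, and $M$ is in turn of order at least $1/c$ for the constant $c$ of the previous day. The resulting constants are of tower type in $k$. For this reason, our method goes only slightly beyond polynomial degrees when the initial opinions are unbiased, and it does not reach $np=(\log n)^{C}$ or the full range of \cref{conj:main}. A better lower bound on the total influence $I(s_t(v))$ for growing $t$ seems to be the main missing ingredient.

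\end{document}
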